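\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:}\ }{\hfill$\Box$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\Minv}{\mathcal{M}^{\mathrm{inv}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{Generic metrics and counterexamples for the strict spinorial Aubin inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

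\begin{abstract}
On a closed spin manifold, the conformal infima of the normalized first positive and first negative Dirac eigenvalues are at most their value on the round sphere. We show that equality does not characterize the sphere in any dimension $n\geq2$: it holds for both signs on every sufficiently long product $S^1\times S^{n-1}$ with the antiperiodic spin structure. We also determine the dimensions in which, on every manifold, a $C^\infty$-generic metric without harmonic spinors makes one of the two inequalities strict. They are exactly $n=3$ and $n=4$. In these dimensions we define the mass endomorphism without a flatness assumption and prove that it is generically nonzero.
\end{abstract}

\section{Introduction}
Let $M$ be a closed connected manifold of dimension $n\geq2$ with a fixed orientation and spin structure $\sigma$. For a Riemannian metric $g$ we write $\lambda_1^+(g)$ and $\lambda_1^-(g)$ for the positive and the negative eigenvalue of the Dirac operator $D^g$ closest to zero, and we put
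\[
\lmin^\pm(M,[g],\sigma):=\inf_{\overline g\in[g]}|\lambda_1^\pm(\overline g)|\,\mathrm{Vol}(M,\overline g)^{1/n}.
\]
These invariants go back to \cite{hij}, \cite{lott}, \cite{baer}, \cite{amm03}. On the round sphere $\Sp^n=(S^n,g_0)$, whose volume we denote by $\omega_n$, both are equal to $\Lambda:=\frac n2\,\omega_n^{1/n}$. In general one has the spinorial Aubin inequality $\lmin^\pm\leq\Lambda$ (see \cite{amm03a}, \cite{aghm}). The strict inequalities
\begin{equation}\label{strict}
\lmin^+(M,[g],\sigma)<\Lambda\quad\textrm{or}\quad\lmin^-(M,[g],\sigma)<\Lambda
\end{equation}
prevent minimizing sequences from concentrating, and so they yield a solution of the spinorial Yamabe equation \cite{amm09}. The corresponding inequality in the Yamabe problem holds for all manifolds not conformal to $\Sp^n$. It has been an open problem whether the same is true of (\ref{strict}); see \cite{sx}, \cite{wx}.

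Ammann, Humbert and Morel \cite{ahm} derived (\ref{strict}) from the nonvanishing of the \emph{mass endomorphism}. This is the constant term of the Green function of $D^g$ at a point $p$ near which $g$ is flat. Hermann \cite{her} proved that, for $n=3$, it is nonzero for a $C^1$-dense set of those metrics which are flat near $p$ and have no harmonic spinors. Ammann, Dahl, Hermann and Humbert \cite{adhh} extended this to all $n\geq3$ and to the $C^\infty$-topology. Because of the flatness assumption, these results do not give (\ref{strict}) for a $C^\infty$-dense set in the space of all metrics. Isobe and Xu \cite{ix} found perturbations of $\Sp^n$, $n\geq4$, satisfying (\ref{strict}). The preprint \cite{sx} asserts (\ref{strict}) for all metrics which are not locally conformally flat, if $n\geq6$. Wei and Xu \cite{wx} recently acknowledged a gap in its proof: the contribution of the Weyl tensor consists of a four-form, which may vanish, and a scalar term of the unfavourable sign. For two-dimensional tori see \cite{ah} and \cite{kmp}; in the latter article equality is conjectured for certain conformal classes.

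Our first result answers the open problem in the negative, in every dimension.

\begin{theorem}\label{thm_product}
Let $n\geq2$ and let $M_L$ be the Riemannian product $(\R/L\Z)\times\Sp^{n-1}$, with the spin structure which is antiperiodic along $\R/L\Z$ (along both circles if $n=2$). There is $L_0=L_0(n)$ such that for all $L\geq L_0$
\[
\lmin^+(M_L)=\lmin^-(M_L)=\Lambda,
\]
and neither infimum is attained.
\end{theorem}

Thus (\ref{strict}) can at best hold generically. Let $\Minv(M)$ be the set of metrics with $\mathrm{Ker}(D^g)=0$. For a trace-free $g$-symmetric endomorphism field $h$ we put $g_h:=g(e^h\cdot,\cdot)$. In dimensions $3$ and $4$ we define the mass endomorphism for all $g\in\Minv(M)$ (Definition \ref{def_mass}), and we remove the flatness assumption from the results of \cite{ahm}, \cite{her}, \cite{adhh}.

\begin{theorem}\label{thm_generic}
Let $n\in\{3,4\}$, $g\in\Minv(M)$ and $p\in M$.
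\begin{itemize}
\item[(a)] If the mass endomorphism of $g$ in $p$ has a positive (resp.\ negative) eigenvalue, then $\lmin^+<\Lambda$ (resp.\ $\lmin^-<\Lambda$).
\item[(b)] For every nonempty open set $V\subset M$ there is a field $k$ with compact support in $V\setminus\{p\}$ such that the mass endomorphism of $g_{tk}$ in $p$ is nonzero for all sufficiently small $t\neq0$.
\end{itemize}
\end{theorem}

In all other dimensions (\ref{strict}) can fail on an open set of metrics. In dimension $3$ the same is true of each of the two inequalities taken separately.

\begin{theorem}\label{thm_open}
\begin{itemize}
\item[(a)] Let $n\geq5$ and let $u:=y_1^2+y_2^2+y_3^2$ on $S^n\subset\R^{n+1}$. For all small $t\neq0$ the metric $g_0+t\,du\otimes du$ has a $C^4$-neighborhood on which $\lmin^+=\lmin^-=\Lambda$.
\item[(b)] Every non-round Berger metric on $S^3$ sufficiently close to $g_0$ has a $C^4$-neighborhood on which, for a suitable orientation, $\lmin^+=\Lambda$.
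\item[(c)] For $n=2$ and $L>L_0$ the metric of $M_L$ has a $C^\infty$-neighborhood on which $\lmin^+=\lmin^-=\Lambda$.
\end{itemize}
\end{theorem}

Combining the last two theorems we obtain

\begin{corollary}\label{cor}
The following statement is true if and only if $n\in\{3,4\}$: on every closed connected spin $n$-manifold $M$, the metrics in $\Minv(M)$ satisfying {\rm(\ref{strict})} are open and dense in $\Minv(M)$ for the $C^\infty$-topology. If $n=3$, or if $n=4$ and $\hat A(M)=0$, these metrics are open and dense in the space of all metrics.
\end{corollary}

We do not classify the conformal classes with $\lmin^\pm=\Lambda$, and we make no claim about four-manifolds with $\hat A(M)\neq0$, for which $\Minv(M)$ is empty. The main external tool for Theorems \ref{thm_product} and \ref{thm_open} is the stability inequality of Wang and Zhang \cite{wz}.

\section{Preliminaries}
We put $\alpha:=\frac{n-1}2$, $q:=\frac{2n}{n+1}$, $q':=\frac{2n}{n-1}$ and $(\varphi,\psi):=\int\re\la\varphi,\psi\ra\,dV$. We write $A\lesssim B$ if $A\leq CB$ with a constant $C$ independent of the parameters which are being varied.

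For $\overline g=f^2g$ one has $D^{\overline g}(f^{-\alpha}\varphi)=f^{-\alpha-1}D^g\varphi$. We always transform spinors $\varphi$ in the domain of $D$ with the factor $f^{-\alpha}$, and spinors $\psi$ in its range with the factor $f^{-\alpha-1}$. Then $\|\varphi\|_{q'}$, $\|\psi\|_q$ and $(\varphi,\psi)$ are conformally invariant. If $D$ is invertible, then $D^{-1}$ maps $L^q$ continuously to $W^{1,q}\subset L^{q'}$.

\begin{theorem}[Ammann \cite{amm03}, \cite{amm09}]\label{thm_ammann}
For $g\in\Minv(M)$ we have
\begin{equation}\label{dual}
\frac1{\lmin^+}=\sup_{0\neq\psi\in L^q}\frac{(\psi,D^{-1}\psi)}{\|\psi\|_q^2}.
\end{equation}
If $\lambda:=\lmin^+<\Lambda$, there is a $C^1$-spinor $\chi$ with $D\chi=|\chi|^{q'-2}\chi$ and $\int|\chi|^{q'}=\lambda^n$.
\end{theorem}

If a metric attains $\lmin^+$, then by H\"older's inequality its first eigenspinor attains the supremum in (\ref{dual}). Replacing Clifford multiplication by its negative turns $D$ into $-D$ and exchanges $\lmin^+$ and $\lmin^-$; on the sphere it amounts to reversing the orientation. Our arguments apply to both choices, so we only discuss $\lmin^+$.

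Let $G$ be the inverse of the Dirac operator of $\Sp^n$ or, equivalently, of $\R^n$. Its Euclidean kernel is Clifford multiplication by $G(x,y)=-\omega_{n-1}^{-1}(x-y)|x-y|^{-n}$. A \emph{bubble} is a spinor of the form
\[
\varphi_{\mu,a,\Phi}(x):=\frac{(n\mu)^\alpha\,\big(\mu-(x-a)\big)\cdot\Phi}{(\mu^2+|x-a|^2)^{n/2}},\qquad\mu>0,\quad a\in\R^n,\quad|\Phi|=1.
\]
For a bubble $\varphi$ we always write $U:=D\varphi$. Then $U=|\varphi|^{q'-2}\varphi$ and $\int|\varphi|^{q'}=\int|U|^q=\Lambda^n$. On $\Sp^n$ the bubbles are the conformal images of the Killing spinors $\kappa$ with $\nabla_X\kappa=-\frac12X\cdot\kappa$ and $|\kappa|=(n/2)^\alpha$.

\begin{theorem}[{Wang and Zhang \cite[Theorem 1.1]{wz}}]\label{thm_wz}
Let $n\geq2$. For every spinor $\psi\in L^q(\Sp^n)$ there are $c\geq0$ and a bubble $\varphi$ such that
\[
\|\psi-cD\varphi\|_q^2\leq C_n\,\delta(\psi),\qquad\textrm{where}\quad\delta(\psi):=\Lambda^{-1}\|\psi\|_q^2-(\psi,G\psi).
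\]
\end{theorem}

Next let $h$ be a trace-free symmetric endomorphism field and $b:=e^{-h/2}$. The metrics $g$ and $g_h$ have the same volume element. Following \cite{bg}, we identify their spinor bundles by sending a $g$-orthonormal frame $(e_i)$ to $(be_i)$. Koszul's formula for the frame $(be_i)$ shows that the Dirac operator of $g_h$ becomes
\begin{align*}
D_h\varphi&=\sum_ie_i\cdot\nabla_{be_i}\varphi+\frac12(\dv b)\cdot\varphi+\theta_h\cdot\varphi,\\
\theta_h&:=\frac14\sum_{i,j,l\textrm{ distinct}}g\big((b^{-1}-1)(\nabla_{be_i}b)e_j,e_l\big)\,e_i\cdot e_j\cdot e_l,
\end{align*}
where $\dv b:=\sum_i(\nabla_{e_i}b)e_i$. The parts of $D_h$ which are linear and quadratic in $h$ are
\begin{align*}
D'_h\varphi&=-\frac12\sum_ie_i\cdot\nabla_{he_i}\varphi-\frac14(\dv h)\cdot\varphi,\\
D''_h\varphi&=\frac18\sum_ie_i\cdot\nabla_{h^2e_i}\varphi+\frac1{16}(\dv h^2)\cdot\varphi+\theta''_h\cdot\varphi,
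\end{align*}
with the three-form
\begin{equation}\label{theta}
\theta''_h=-\frac1{16}\sum_{i,j,l\textrm{ distinct}}g\big(h(\nabla_{e_i}h)e_j,e_l\big)\,e_i\cdot e_j\cdot e_l.
\end{equation}
For fixed $h$, the operators $D_h$, $D'_h$, $D''_h$ are covariant under conformal changes of $g$.

The energy momentum tensor $\frac12\re\la X\cdot\nabla_Y\varphi+Y\cdot\nabla_X\varphi,\varphi\ra$ of a bubble is a multiple of the metric. This is clear for Killing spinors, and the property is conformally invariant (see \cite{her}). Vectors act skew-adjointly and three-forms act self-adjointly on spinors. Hence every bubble satisfies
\begin{equation}\label{pointwise}
\re\la(D_h-D)\varphi,\varphi\ra=\Big(\frac{\tr b}n-1\Big)|\varphi|^{q'}+\la\theta_h\cdot\varphi,\varphi\ra,
\end{equation}
and here $\tr b-n=\frac18|h|^2+O(|h|^3)$.

We now define the mass endomorphism. Let $n\in\{3,4\}$ and $g\in\Minv(M)$, and take normal coordinates $x$ on a small ball $B$ around $p$. Multiply $g$ by a conformal factor such that $\det(g_{ij})=1$ on $B$. This factor is $1+O(|x|^2)$. Thus on $B$ the new metric is $(g_{eucl})_h$ with $h=O(|x|^2)$, and its Dirac operator, again denoted by $D^g$, is $D_h$. Choose a cut-off function $\eta\in C_c^\infty(B)$ equal to $1$ near $p$. For $\Phi\in\Sigma_pM$ put
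\[
S_\Phi:=\eta\,G(\cdot,0)\Phi,\qquad R_\Phi:=D^gS_\Phi\quad\textrm{on }M\setminus\{p\}.
\]
Since $n\leq4$, the spinor $R_\Phi=O(|x|^{2-n})$ lies in $L^q$, and $\la\theta_h\cdot S_\Phi,S_\Phi\ra=O(|x|^{5-2n})$ is integrable.

\begin{definition}\label{def_mass}
The mass endomorphism in $p$ is the self-adjoint endomorphism $m^g$ of $\Sigma_pM$ with
\[
\la m^g\Phi,\Phi\ra=\big(R_\Phi,(D^g)^{-1}R_\Phi\big)-\int_B\la\theta_h\cdot S_\Phi,S_\Phi\ra\,dx.
\]
\end{definition}

By conformal covariance the choice of the factor outside $B$ is irrelevant. So is the choice of $\eta$. Indeed, for $G_\Phi:=G(\cdot,0)\Phi$ and real functions $f_1,f_2$ one computes
\[
\re\la D_h(f_1G_\Phi),f_2G_\Phi\ra=f_1f_2\la\theta_h\cdot G_\Phi,G_\Phi\ra.
\]
Hence, if $\eta$ is replaced by $\tilde\eta$, both integrals in the definition increase by $\int(\tilde\eta^2-\eta^2)\la\theta_h\cdot G_\Phi,G_\Phi\ra$.

Suppose that $g$ is flat on $B$. Then the Green function of $D^g$ applied to $\Phi$ is $S_\Phi+w$ with $w=-(D^g)^{-1}R_\Phi$, and
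\[
\re\la w(p),\Phi\ra=(D^gw,S_\Phi+w)=\big(R_\Phi,(D^g)^{-1}R_\Phi\big).
\]
So in this case $m^g$ is the mass endomorphism of \cite{ahm} and \cite{her}.

\section{Proof of the results}

\subsection{Long products}
We begin with an estimate which turns Theorem \ref{thm_wz} into a bound for a weighted remainder. Remainders of this kind are used in \cite{fz}.

\begin{lemma}\label{lem_weight}
Let $\varphi$ be a bubble, $r\in L^q$ and $N(r):=\int(|U|+|r|)^{q-2}|r|^2$. Then
\[
N(r)\lesssim\delta(U+r)+\|r\|_q^2.
\]
Moreover, for every measurable set $E$, every spinor $v$ and every $\varepsilon>0$,
\begin{align}
\|1_Er\|_q^2&\leq\big(\|1_EU\|_q+\|1_Er\|_q\big)^{2-q}N(r),\label{holder}\\
|(r,v)|&\leq\varepsilon N(r)+C_\varepsilon\int\big(|U|^{2-q}|v|^2+|v|^{q'}\big).\label{young}
\end{align}
\end{lemma}
\begin{pf}
Let $\psi=U+r$. The Hessian of $\frac1q|z|^q$ is at least $(q-1)|z|^{q-2}$, and $|U|^{q-2}U=\varphi=GU$. Therefore
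\begin{align*}
\tfrac1q\|\psi\|_q^q&\geq\tfrac1q\Lambda^n+(\varphi,r)+\tfrac{q-1}2N(r),\\
\tfrac12(\psi,G\psi)&=\tfrac12\Lambda^n+(\varphi,r)+\tfrac12(r,Gr).
\end{align*}
Subtraction gives
\[
\tfrac{q-1}2N(r)\leq\Big[\tfrac1q\|\psi\|_q^q-\tfrac1{2\Lambda}\|\psi\|_q^2-\tfrac1{2n}\Lambda^n\Big]+\tfrac12\delta(\psi)+\tfrac12(r,Gr).
\]
The bracket is nonpositive, because the maximum of $s^q/q-s^2/(2\Lambda)$ over $s\geq0$ is $\Lambda^n/(2n)$. This proves the first claim. Inequality (\ref{holder}) is H\"older's inequality. For (\ref{young}) apply Young's inequality with exponents $2,2$ where $|r|\leq|U|$, and with exponents $q,q'$ elsewhere.
\end{pf}

We identify $\R^n\setminus\{0\}$ conformally with the cylinder $\R\times\Sp^{n-1}$ by $x=e^t\xi$. In this subsection pointwise norms refer to the cylinder unless stated otherwise. For $y=e^{t'}\xi'$ we have
\begin{equation}\label{kernel}
|G(x,y)|=\omega_{n-1}^{-1}\big(2\cosh(t-t')-2\la\xi,\xi'\ra\big)^{-\alpha}.
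\end{equation}
This kernel is locally integrable, and it is $O(e^{-\alpha|t-t'|})$ for $|t-t'|\geq1$.

In order to cover Theorem \ref{thm_open}(c) we allow a twist. Let $\tau=0$ if $n\geq3$ and $|\tau|\leq1$ if $n=2$. Let $\rho$ be the rotation covered by $\tilde\rho:=\cos\frac\tau2+\sin\frac\tau2\,e_1\cdot e_2$. In both cases the Clifford product of a power of $\tilde\rho$ with a vector is a vector. The isometry $x\mapsto e^{-L}\rho x$ of the cylinder acts on spinors, through $\tilde\rho$, by a unitary operator $T$. It commutes with $G$, and
\[
T\varphi_{\mu,a,\Phi}=\varphi_{e^{-L}\mu,\;e^{-L}\rho a,\;\tilde\rho\Phi}.
\]
Let $M_{L,\tau}$ be the quotient of the cylinder by this isometry, with the spin structure whose spinors are the solutions of $T\psi=-\psi$. Then $M_{L,0}=M_L$. The Dirac operator of $M_{L,\tau}$ is invertible, since $D^2\geq\alpha^2$.

Let $\Omega=\{|t-t_0|\leq L/2\}$ be a fundamental domain, let $\psi$ be a spinor on $M_{L,\tau}$, and put $\psi_0:=1_\Omega\psi$. Then $D^{-1}\psi=\sum_{k\in\Z}(-1)^kT^kG\psi_0$. Hence
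\begin{equation}\label{split}
(\psi,D^{-1}\psi)-\Lambda^{-1}\|\psi\|_q^2=-\delta(\psi_0)+(\psi_0,H\psi_0),
\end{equation}
where the left hand side is computed on $M_{L,\tau}$ and
\[
H:=\sum_{k\neq0}(-1)^k\,1_\Omega T^kG\,1_\Omega.
\]
The operator $H$ is formally self-adjoint. Let $E\subset\Omega$ be the set of points at distance at most $\sqrt L$ from $\partial\Omega$. Apart from the terms $k=\pm1$ on $E\times E$, the kernel of $H$ is $O(e^{-\alpha\sqrt L})$ by (\ref{kernel}). Since $\mathrm{Vol}(\Omega)\lesssim L$ and $G:L^q\to L^{q'}$ is bounded, we get
\begin{equation}\label{Hbound}
|(\chi,H\chi)|\lesssim\|1_E\chi\|_q^2+o(1)\|\chi\|_q^2\qquad\textrm{as }L\to\infty,
\end{equation}
uniformly in $\chi$.

The next lemma says that the interaction of a bubble with its translates has the unfavourable sign. It is essential that the estimates are uniform as $\mu\to0$.

\begin{lemma}\label{lem_inter}
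Let $\varphi=\varphi_{\mu,a,\Phi}$ with $\mu^2+|a|^2=1$, let $t_0$ stay in a bounded set, and put $v:=HU$. For large $L$ we have, uniformly in $\mu,a,\Phi,\tau$,
\[
-(U,v)\gtrsim\mu^ne^{-\alpha L},\qquad\int\big(|U|^{2-q}|v|^2+|v|^{q'}\big)\lesssim\mu^nLe^{-\alpha L-L/2}.
\]
\end{lemma}
\begin{pf}
We have $|\varphi|=f^\alpha$, $|U|=f^{\alpha+1}$ and $|U|^{2-q}=f$, where
\begin{equation}\label{f}
f=\frac{n\mu|x|}{\mu^2+|x-a|^2}=\frac{n\mu}{2\cosh t-2\la a,\xi\ra}.
\end{equation}
Thus $f\lesssim\mu e^{-|t|}$ for $|t|\geq1$. Put $U_0:=1_\Omega U$ and $U_1:=U-U_0$. From $|U_1|\lesssim\mu^{\alpha+1}e^{-(\alpha+1)|t|}$ and (\ref{kernel}) we get $|GU_1|\lesssim\mu^{\alpha+1}e^{-\alpha|t|}$. So both $\chi=\varphi$ and $\chi=GU_0=\varphi-GU_1$ satisfy
\begin{equation}\label{decay}
|\chi|\lesssim\mu^\alpha e^{-\alpha|t|}\quad\textrm{for }|t|\geq1,\qquad\int_{|t|\leq1}|\chi|\lesssim\mu^\alpha.
\end{equation}

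For the first inequality put $I_k:=(U,T^k\varphi)$, so that $I_{-k}=I_k$. We have
\[
(U_0,T^kGU_0)=I_k-(U_1,T^k\varphi+T^{-k}GU_0).
\]
By (\ref{decay}), and since $2\alpha+1=n$, the last term is bounded by a multiple of
\[
\mu^n\int_{|t-t_0|\geq L/2}e^{-(\alpha+1)|t|-\alpha|t\pm kL|}\,dt\lesssim\mu^ne^{-\alpha|k|L-L/2}.
\]
We compute $I_k$ for $k\geq1$ in the Euclidean metric. With $s:=e^{-kL}$ and $a_k:=s\rho^ka$, the formula for the bubble $T^k\varphi$ gives
\[
\big|T^k\varphi(x)-\omega_{n-1}(ns\mu)^\alpha G(x,a_k)\tilde\rho^k\Phi\big|\lesssim\frac{(s\mu)^\alpha}{|x-a_k|^{n-1}}\min\Big\{1,\frac{s\mu}{|x-a_k|}\Big\}.
\]
We integrate this against $|U|$. On $\{|x|\leq\frac12\}$ we use $|U|\lesssim\mu^{\alpha+1}$, and on the complement we use $\int_{\R^n}|U|\lesssim\mu^\alpha$. The result is $O(\mu^ns^{\alpha+1/2})$. Since $GU=\varphi$, it follows that
\begin{align*}
I_k&=\omega_{n-1}(ns\mu)^\alpha\re\la\varphi(a_k),\tilde\rho^k\Phi\ra+O(\mu^ns^{\alpha+1/2})\\
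&=\omega_{n-1}n^{n-1}\mu^ns^\alpha\big(\cos\tfrac{k\tau}2+O(s^{1/2})\big).
\end{align*}
In the second step we used that $\tilde\rho^{-k}\cdot(a_k-a)$ is a vector and so does not contribute to the real part. Summing with the signs $(-1)^k$ we obtain
\[
(U,v)=-2\omega_{n-1}n^{n-1}\mu^ne^{-\alpha L}\big(\cos\tfrac\tau2+O(e^{-L/2})\big),
\]
which proves the first inequality.

By (\ref{decay}) we have $|v|\lesssim\mu^\alpha e^{-\alpha(L-|t|)}$ on $\Omega$. Since $\alpha q'=n$ and $2\alpha\geq1$, this gives
\[
\int|v|^{q'}+\int_{|t|\geq1}f|v|^2\lesssim\mu^nLe^{-\alpha L-L/2}.
\]
It remains to show that $\int_{|t|\leq1}f|v|^2\lesssim\mu^ne^{-2\alpha L}$. If $n\geq3$ or $\mu\geq\frac12$, this follows from $\int_{|t|\leq1}f\lesssim\mu$.

Let $n=2$ and $\mu<\frac12$, so that $a$ lies in $\{|t|\leq\frac12\}$. The kernel of $H$ satisfies $|H(a,y)|\lesssim e^{-\alpha(L-|t'|)}$. The endomorphism $H(a,a)$ is self-adjoint, and it is also Clifford multiplication by a real vector. Hence it is zero. Both $v$ and $H(\cdot,a)=H(a,\cdot)^*$ are harmonic on $\{|t|<2\}$. Interior estimates therefore give $|H(a,y)|\lesssim e^{-\alpha L}|y-a|$ and $|\nabla v|\lesssim\mu^\alpha e^{-\alpha L}$ on $\{|t|\leq1\}$. Integrating the two bounds for $H(a,\cdot)$ against $|U|$ we find $|v(a)|\lesssim\mu^{\alpha+1}|\log\mu|\,e^{-\alpha L}$. Thus
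\[
|v(x)|^2\lesssim\mu^{2\alpha}e^{-2\alpha L}(\mu+|x-a|^2)\qquad\textrm{for }|t|\leq1.
\]
Since $\int_{|t|\leq1}(\mu+|x-a|^2)f\lesssim\mu$, the claim follows.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm_product} and Theorem \ref{thm_open}(c)]
We show that, for large $L$, the left hand side of (\ref{split}) is negative for all $\psi\neq0$. Together with (\ref{dual}) and $\lmin^+\leq\Lambda$ this proves Theorem \ref{thm_product}. It also proves Theorem \ref{thm_open}(c): by uniformization, a torus close to $M_L$ is conformally equivalent, with its spin structure, to some $M_{L',\tau}$ with $(L',\tau)$ close to $(L,0)$.

Suppose that along a sequence $L\to\infty$ there are spinors $\psi\neq0$ for which (\ref{split}) is nonnegative. We normalize them by $\|\psi\|_q^q=\Lambda^n$.

We first choose the fundamental domain. Call $\frac12\log(\mu^2+|a|^2)$ the \emph{position} of the bubble $\varphi_{\mu,a,\Phi}$. By (\ref{f}) and translation, $U$ decays exponentially in the $t$-distance from its position, uniformly for all bubbles. By averaging over $t_0$ we find fundamental domains $\Omega'$ whose collars $E'$ satisfy $\|1_{E'}\psi\|_q\to0$. Then $\delta(1_{\Omega'}\psi)\to0$ by (\ref{split}) and (\ref{Hbound}). By Theorem \ref{thm_wz} there are bubbles $\varphi'$ with $\|1_{\Omega'}\psi-U'\|_q\to0$. Let $\Omega$ be the fundamental domain centered at the position of $\varphi'$. Then
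\[
\|1_{\Omega\setminus\Omega'}\psi\|_q=\|1_{\Omega'\setminus\Omega}\psi\|_q\to0.
\]
Thus $\psi_0=1_\Omega\psi$ satisfies $\|\psi_0-U'\|_q\to0$ and $\delta(\psi_0)\to0$.

We apply Theorem \ref{thm_wz} to $\psi_0$ and multiply $\psi$ by a factor tending to $1$. By Lemma \ref{lem_weight} we obtain a bubble $\varphi$ with
\[
\psi_0=U+r,\qquad\|r\|_q^2+N(r)\lesssim\delta(\psi_0)\to0.
\]
Since $\|U-U'\|_q\to0$, the positions of $\varphi$ and $\varphi'$ are at bounded distance. After a translation in $t$ we are in the situation of Lemma \ref{lem_inter}. In particular $\|1_EU\|_q\to0$. So (\ref{Hbound}) and (\ref{holder}) give $|(r,Hr)|\leq o(1)N(r)$. Now (\ref{split}), Lemma \ref{lem_inter} and (\ref{young}) yield, with a constant $c>0$,
\begin{align*}
0&\leq-\delta(\psi_0)+(U,v)+2(r,v)+(r,Hr)\\
&\leq-\big(c-2\varepsilon-o(1)\big)N(r)-\mu^ne^{-\alpha L}\big(c-C_\varepsilon Le^{-L/2}\big).
\end{align*}
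For $\varepsilon=c/4$ and large $L$ the right hand side is negative. This is a contradiction.
\end{pf}

\subsection{Dimensions three and four}

\begin{pf}[Proof of Theorem \ref{thm_generic}]
We use the metric and the notation of Definition \ref{def_mass}.

(a) Let $|\Phi|=1$ and $\la m^g\Phi,\Phi\ra>0$. Let $\varphi=\varphi_{\mu,0,\Phi}$ be the Euclidean bubble, and put
\[
\psi:=\eta U,\qquad R:=D^g(\eta\varphi)-\psi.
\]
Since $(D^g)^{-1}\psi=\eta\varphi-(D^g)^{-1}R$, we have
\[
\big(\psi,(D^g)^{-1}\psi\big)=(\psi,\eta\varphi)-(R,\eta\varphi)+\big(R,(D^g)^{-1}R\big).
\]
As $\mu\to0$, both $(\psi,\eta\varphi)$ and $\|\psi\|_q^q$ are $\Lambda^n+O(\mu^n)$. By (\ref{pointwise}) and $h=O(|x|^2)$,
\[
(R,\eta\varphi)=\int\eta^2\la\theta_h\cdot\varphi,\varphi\ra\,dx+O(\mu^n|\log\mu|).
\]
Let $c_n:=n^\alpha\omega_{n-1}$. Then $\mu^{-\alpha}\eta\varphi\to c_nS_\Phi$ and $\mu^{-\alpha}R\to c_nR_\Phi$ pointwise. These families are bounded by multiples of $|x|^{1-n}$ and $|x|^{2-n}$ respectively. Dominated convergence gives
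\[
\big(\psi,(D^g)^{-1}\psi\big)=\Lambda^n+c_n^2\mu^{n-1}\la m^g\Phi,\Phi\ra+o(\mu^{n-1}).
\]
For small $\mu$ the quotient in (\ref{dual}) is therefore larger than $\Lambda^{-1}$.

(b) After shrinking $V$ and $B$ we may assume that they are disjoint. The spinor $u_\Phi:=S_\Phi-(D^g)^{-1}R_\Phi$ is harmonic on $M\setminus\{p\}$. For $\Phi\neq0$ it is not identically zero, because $S_\Phi\notin L^{q'}$. By unique continuation it is nonzero on an open dense set.

We claim that there are $\Phi$, a point $x_0\in V$ and orthonormal vectors $e_1,e_2,e_3$ at $x_0$ with
\begin{equation}\label{threeform}
\la e_1\cdot e_2\cdot e_3\cdot u_\Phi,u_\Phi\ra(x_0)\neq0.
\end{equation}
For $n=3$ this is clear, since $e_1\cdot e_2\cdot e_3=\pm1$. For $n=4$ take $\Phi$ with both chiral components nonzero. The map $\Phi\mapsto u_\Phi$ reverses chirality, so both components $u^\pm$ of $u_\Phi(x_0)$ are nonzero for some $x_0\in V$. The map $X\mapsto X\cdot u^+$ is a real isomorphism $T_{x_0}M\to\Sigma^-_{x_0}M$. Choose an orthonormal basis such that $e_4\cdot u^+$ is a positive multiple of $u^-$. The left hand side of (\ref{threeform}) is then $\pm2\re\la e_4\cdot u^+,u^-\ra\neq0$.

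Let $k$ be supported in $V$. Passing from $g$ to $g_{tk}$ changes only the operator $(D^g)^{-1}$ in Definition \ref{def_mass}. On $V$ we have $(D^g)^{-1}R_\Phi=-u_\Phi$. Hence $\la m^{g_{tk}}\Phi,\Phi\ra$ is smooth near $t=0$, and by the Neumann series its Taylor coefficient of $t^2$ is
\begin{equation}\label{second}
\big(D'_ku_\Phi,(D^g)^{-1}D'_ku_\Phi\big)-(D''_ku_\Phi,u_\Phi).
\end{equation}
It suffices to find $k$ for which this number is nonzero.

Extend the basis at $x_0$ to a local orthonormal frame with $e_1=\nabla s/|\nabla s|$ for some function $s$. Let $\zeta\not\equiv0$ be a cut-off function supported so close to $x_0$ that the function in (\ref{threeform}) has constant sign on its support. For $N>0$ put
\[
k:=\zeta\cos(Ns)\,(e_2\otimes e_2-e_3\otimes e_3)+\zeta\sin(Ns)\,(e_2\otimes e_3+e_3\otimes e_2).
\]
Since $k(\nabla s)=0$, the fields $k$ and $\dv k$ are bounded uniformly in $N$. Moreover $k^2$ does not depend on $N$, and (\ref{theta}) gives
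\[
\theta''_k=\tfrac N8\,\zeta^2|\nabla s|\,e_1\cdot e_2\cdot e_3+O(1).
\]
So (\ref{second}) equals $-\frac N8\int\zeta^2|\nabla s|\la e_1\cdot e_2\cdot e_3\cdot u_\Phi,u_\Phi\ra+O(1)$. This is nonzero for large $N$.
\end{pf}

\subsection{Perturbations of the round sphere}
In this subsection the background metric is $g_0$. We put $\nu:=1$ if $n=3$ and $\nu:=2$ if $n\geq5$, so that $\nu\leq\alpha$. As in \cite{ix} and \cite{wx}, we expand the energy to second order in the metric. Here we need a lower bound which is uniform over all bubbles.

Every bubble has the form $\varphi_{\mu,0,\Phi}$ with $0<\mu\leq1$ in a stereographic chart whose origin is a suitable point $z\in S^n$. We call $z$ its \emph{center} and $\mu$ its \emph{scale}. The dilation $\gamma(x)=\mu x$ of this chart pulls the bubble back to a Killing spinor $\kappa$.

Let $\cC X$ be the trace-free part of the Lie derivative of $g_0$ along a vector field $X$, viewed as an endomorphism. The operator $\cC$ commutes with conformal transformations. Every trace-free symmetric field $h$ has a decomposition $\gamma^*h=k+\cC X$ with $\dv k=0$, in which $k$ is unique. We define
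\begin{equation}\label{Q}
\cQ_\varphi(h):=(D''_k\kappa,\kappa)=\int\Big(\frac1{16}|k|^2|\kappa|^2+\la\theta''_k\cdot\kappa,\kappa\ra\Big)dV,
\end{equation}
where the second equality comes from (\ref{pointwise}). Clearly $\cQ_\varphi(h+\cC X)=\cQ_\varphi(h)$ for all $X$.

Consider the functional
\[
I(h,\chi):=\frac12(D_h\chi,\chi)-\frac1{q'}\int|\chi|^{q'}.
\]
By (\ref{pointwise}), $(0,\varphi)$ is a critical point of $I$ with respect to both variables. The Hessian at this point is
\[
B_\varphi(h,w):=(D''_h\varphi,\varphi)+2(D'_h\varphi,w)+(P_\varphi w,w),
\]
where $P_\varphi$ is the linearization of $\chi\mapsto D\chi-|\chi|^{q'-2}\chi$ at $\varphi$.

\begin{lemma}\label{lem_hess}
For all bubbles $\varphi$, all $h$ and all $w\in W^{1,q}$,
\[
|B_\varphi(h,w)-\cQ_\varphi(h)|\lesssim\|P_\varphi w+D'_h\varphi\|_q\,\big(\|w\|_{q'}+\|D'_h\varphi\|_q\big).
\]
\end{lemma}
\begin{pf}
By conformal invariance we may assume $\varphi=\kappa$. Then $D'_h\kappa=-\frac14(\dv h)\cdot\kappa$. Write $h=k+\cC X$ with $\dv k=0$ and with $X$ orthogonal to the kernel of $\cC$. Then $D'_k\kappa=0$. The elliptic equation $\dv\cC X=\dv h$ gives $\|X\|_{W^{2,q}}\lesssim\|D'_h\kappa\|_q$.

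The functional $I$ is invariant under diffeomorphisms and conformal changes. Transporting $(g_0,\kappa)$ by the flow of $X$ therefore produces a curve of critical points of $I$. Its initial velocity $(\cC X,w_X)$ lies in the null space of $B_\kappa$. Here $w_X$ is the sum of the spinorial Lie derivative of $\kappa$ (see \cite{bg}) and a multiple of $(\dv X)\kappa$. So $|w_X|\lesssim|X|+|\nabla X|$, and $\|w_X\|_{q'}\lesssim\|D'_h\kappa\|_q$. With $w':=w-w_X$ we get
\[
B_\kappa(h,w)=B_\kappa(k,w')=\cQ_\kappa(h)+(P_\kappa w',w'),\qquad P_\kappa w'=P_\kappa w+D'_h\kappa.
\]
H\"older's inequality finishes the proof.
\end{pf}

We say that $h$ is \emph{normalized at} $o\in S^n$ if $h=W+O(|x|^3)$ in a stereographic chart with origin $o$, where $W$ is a homogeneous quadratic polynomial with $W(x)x=0$ and with vanishing Euclidean divergence.

\begin{lemma}\label{lem_gauge}
Let $o\in S^n$.
\begin{itemize}
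\item[(a)] If $\|h\|_{C^4}$ is small, there are a vector field $X$, a diffeomorphism $\Theta$ fixing $o$, and a field $\tilde h$ normalized at $o$, such that $\Theta^*g_h$ is conformal to $g_{\tilde h}$ and
\[
\|X\|_{C^4}+\|\Theta-\mathrm{id}\|_{C^1}\lesssim\|h\|_{C^2},\qquad\|\tilde h-h-\cC X\|_{C^3}\lesssim\|h\|_{C^4}^2.
\]
\item[(b)] For every $h$ there is $X$ with $\|X\|_{C^4}\lesssim\|h\|_{C^2}$ such that $h+\cC X$ is normalized at $o$.
\end{itemize}
\end{lemma}
\begin{pf}
In the chart consider the metric $e^{2f}(g_{eucl})_h$, where $f$ is the homogeneous quadratic polynomial for which the Ricci tensor vanishes at $0$. Let $\exp$ be its exponential map at $0$, and let $x+F_h(x)$ be the cubic Taylor polynomial of $x\mapsto\exp(e^{-h(0)/2}x)$. The coefficients of $F_h$ are smooth functions of the $2$-jet of $h$ at $0$, and they vanish for $h=0$.

With a fixed cut-off function $\eta$ equal to $1$ near $0$, put $X:=\eta F_h$ and $\Theta(x):=x+X(x)$. The pull-back of the above metric by $\Theta$ is $\delta_{ij}-\frac13\sum_{k,l}W_{ikjl}x^kx^l+O(|x|^3)$ with a totally trace-free curvature tensor $W_{ikjl}$. Hence the trace-free part $\tilde h$ of its logarithm is normalized. The estimates in (a) follow from Taylor's formula. For (b), apply this construction to $sh$ and differentiate at $s=0$.
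\end{pf}

\begin{lemma}\label{lem_size}
Let $h$ be normalized at $o$, with $\|h\|_{C^3}\leq t\leq1$. Let $\varphi$ be a bubble whose center and scale satisfy $\mathrm{dist}(z,o)\lesssim\mu$. Then
\begin{align*}
\|D'_h\varphi\|_q&\lesssim t\mu^\nu,&\|(D_h-D-D'_h)\varphi\|_q&\lesssim t^2\mu^\nu,\\
|(D''_h\varphi,\varphi)|&\lesssim t^2\mu^{2\nu},&|((D_h-D-D''_h)\varphi,\varphi)|&\lesssim t^3\mu^{2\nu}.
\end{align*}
\end{lemma}
\begin{pf}
We use the chart with origin $o$. Outside its unit ball, $\varphi$ and $\nabla\varphi$ are $O(\mu^\alpha)$ in the round metric. The required bounds hold on that region by (\ref{pointwise}) and $\alpha\geq\nu$. For the same reason we may assume that $\mu$ is small.

On the unit ball we compute in the Euclidean metric. After changing $\mu$ by a bounded factor we have $\varphi=\varphi_{\mu,a,\Phi}$ with $|a|\lesssim\mu$. Put $\varrho:=\mu+|x|$. Then
\[
|\varphi|+\varrho|\nabla\varphi|\lesssim\mu^\alpha\varrho^{1-n}\leq\mu^\nu\varrho^{-\alpha-\nu}.
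\]
Since $\tr h=0$, differentiation of the bubble gives
\[
D'_h\varphi=\Big(\frac n2\,\frac{h(x)(x-a)}{\mu^2+|x-a|^2}-\frac14\dv h\Big)\cdot\varphi.
\]
By the normalization, $|D'_h\varphi|\lesssim t(\mu+\varrho^2)|\varphi|$. We also have
\[
|(D_h-D-D'_h)\varphi|\lesssim t^2\varrho^3(|\varphi|+\varrho|\nabla\varphi|).
\]
The function $\varrho^{-\alpha}$ is bounded in $L^q$ on the unit ball. This proves the first two estimates, except for the term $\mu|\varphi|$ when $n\geq5$. In that case $\|\varphi\|_{L^q(\R^n)}$ is finite and, by scaling, a constant multiple of $\mu$.

For the last two estimates we use (\ref{pointwise}) and the bounds
\begin{equation}\label{integrals}
\int_{|x|\leq1}\varrho^4|\varphi|^{q'}\lesssim\mu^n\int_{|x|\leq1}\varrho^{4-2n}\lesssim\mu^{2\nu},\qquad\int_{|x|\leq1}\varrho^4|\varphi|^2\lesssim\mu^{2\nu}.
\end{equation}
We have $|h|\lesssim t\varrho^2$, $|\theta_h-\theta''_h|\lesssim t^3\varrho^5$ and $|\theta''_h-\theta''_W|\lesssim t^2\varrho^4$. So only $\int_{|x|\leq1}\la\theta''_W\cdot\varphi,\varphi\ra$ remains to be estimated. The coefficients of $\theta''_W$ are homogeneous cubic polynomials. Moreover
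\[
\varphi=-(n\mu)^\alpha(\mu^2+|x|^2)^{-n/2}\,x\cdot\Phi+O(\mu^{\alpha+1}\varrho^{-n}).
\]
The leading term gives an odd integrand. The rest contributes at most a multiple of $t^2\mu^n\int\varrho^{4-2n}$, which is covered by (\ref{integrals}).
\end{pf}

Lemma \ref{lem_gauge}(b) with $o=z$, Lemma \ref{lem_size}, and Lemma \ref{lem_hess} with $w=0$ show that
\begin{equation}\label{Qbound}
|\cQ_\varphi(h)|\lesssim\mu^{2\nu}\|h\|_{C^3}^2\qquad\textrm{for all $h$ and all bubbles $\varphi$.}
\end{equation}
By polarization the associated bilinear form satisfies the corresponding bound.

We now choose the direction of the perturbation. For $n\geq5$ let $h_*$ be the trace-free part of $du\otimes du$, with $u$ as in Theorem \ref{thm_open}. For $n=3$ we regard $\Sp^3$ as a Lie group, with a left-invariant orthonormal frame satisfying $[e_i,e_j]=2\sum_l\epsilon_{ijl}e_l$. Passing to the opposite group structure if necessary, we may assume that $e_1\cdot e_2\cdot e_3=1$ on spinors. Let $h_*$ be any nonzero left-invariant trace-free symmetric field.

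\begin{lemma}\label{lem_pos}
All bubbles $\varphi$ satisfy $\cQ_\varphi(h_*)\gtrsim\mu^{2\nu}$.
\end{lemma}
\begin{pf}
Write $\gamma^*h_*=k+\cC X$ with $\dv k=0$.

\emph{The case $n\geq5$.} The function $u$ is invariant under $\mathrm O(3)\times\mathrm O(n-2)$. Hence the axes of the chart with origin $z$ can be chosen such that the reflections $x_i\mapsto-x_i$, $2\leq i\leq n$, preserve $u$. They commute with $\gamma$, so they preserve $k$ and the three-form $\theta:=\theta''_k$. In this chart $\kappa=|\kappa|(1+|x|^2)^{-1/2}(1-x)\cdot\Phi$. Therefore $\int\la\theta\cdot\kappa,\kappa\ra=|\kappa|^2\la\Xi\cdot\Phi,\Phi\ra$, where
\[
\Xi:=\int\frac{(1+x)\cdot\theta\cdot(1-x)}{1+|x|^2}\,dV=\int\frac{\theta-x\cdot\theta\cdot x+2x\wedge\theta}{1+|x|^2}\,dV.
\]
This is an element of $\bigwedge^3\R^n\oplus\bigwedge^4\R^n$ which is invariant under all these reflections. So it is zero. By (\ref{Q}) it remains to prove $\|k\|_2\gtrsim\mu^2$.

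Let $\mathcal W(h)$ be the derivative at $s=0$ of the $(1,3)$ Weyl tensor of $g_{sh}$. We claim that $\mathcal W(h_*)$ has no zeros. The metric $g_0+s\,du\otimes du$ is induced on the graph of $\sqrt s\,u$ in $\Sp^n\times\R$. We have $\nabla^2u=2A-2ug_0$, where $A:=dy_1^2+dy_2^2+dy_3^2$. By the Gauss equation, $\mathcal W(h_*)$ is a nonzero multiple of the Weyl part of the Kulkarni--Nomizu square of $A$. Since $n\geq5$, every tangent space of $S^n\subset\R^3\oplus\R^{n-2}$ contains orthonormal vectors $v_1,v_2\in\R^3$ and $v_3,v_4\in\R^{n-2}$. Consider the combination $K_{12}+K_{34}-K_{13}-K_{24}$ of sectional curvatures. It vanishes on Kulkarni--Nomizu products with $g_0$, but not on the square of $A$. This proves the claim.

In the chart, $\mathcal W$ is a homogeneous second order operator with constant coefficients, and it annihilates $\cC X$. Thus $\mathcal W(k)(x)=\mu^2\mathcal W(h_*)(\mu x)$. By compactness there is $r_0>0$, independent of $z$, such that $\la\mathcal W(h_*)(x),\mathcal W(h_*)(0)\ra\gtrsim1$ for $|x|\leq r_0$. We pair $\mathcal W(k)$ with $\mathcal W(h_*)(0)$ times a fixed nonnegative cut-off function supported in this ball. Two integrations by parts give $\mu^2\lesssim\|k\|_2$.

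\emph{The case $n=3$.} We use the classical decomposition of tensor fields under left and right translations. Let $V_j$ be the representation of $\mathrm{SU}(2)$ of dimension $2j+1$. By the Peter--Weyl theorem, the complexified trace-free symmetric fields decompose as $\bigoplus_jV_j\otimes(V_j\otimes V_2)$. So they consist of the types $V_j\otimes V_l$ with $l-j\in\Z$ and $|l-j|\leq2\leq j+l$, each occurring once. In the same way the vector fields consist of the types with $|l-j|\leq1\leq j+l$. Those with $j+l=1$ form the ten-dimensional kernel of $\cC$. Hence the closed subspace $\im\cC$ consists exactly of the tensor types with $|l-j|\leq1$. The divergence-free fields consist of the types with $l-j=\pm2$. The field $h_*$ has type $(j,l)=(0,2)$.

We claim that $k$ contains only types with $l-j=2$. Let $\Pi$ be the projection onto the types with $l-j=-2$. The dilation $\gamma$ belongs to the flow $\gamma_s$ of a conformal vector field $Y$ of type $(\frac12,\frac12)$. The Lie derivative $\mathcal L_Y$ preserves $\im\cC$, and by the Clebsch--Gordan rule it changes $l-j$ by at most $1$. So the commutator $[\Pi,\mathcal L_Y]$ takes values in $\im\cC$. It follows that $\frac d{ds}\gamma_{-s}^*\Pi\gamma_s^*h_*\in\im\cC$. Since $\Pi h_*=0$, we get $\Pi\gamma_s^*h_*\in\im\cC$, and therefore $\Pi\gamma_s^*h_*=0$. This proves the claim.

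Let $J_ie_j:=\sum_l\epsilon_{ijl}e_l$, and put $\rot k:=\sum_i[J_i,\nabla_{e_i}k]$. On matrices with respect to our frame we have $\nabla_{e_i}=\partial_{e_i}+[J_i,\cdot]$ and $\mathcal L_{e_i}=\partial_{e_i}+2[J_i,\cdot]$. Thus
\[
4\rot=\sum_i\mathcal L_{e_i}^2-\sum_i\partial_{e_i}^2
\]
is a difference of Casimir operators, and $\rot$ acts on the type $(j,l)$ by $j(j+1)-l(l+1)$. Moreover
\[
\la k,\rot k\ra=2\sum_{i,j,l}\epsilon_{ijl}\,g_0\big(k(\nabla_{e_i}k)e_j,e_l\big).
\]
By (\ref{theta}), $\theta''_k$ therefore acts on spinors as $-\frac1{32}\la k,\rot k\ra$. On the type $(j,j+2)$ the operator $2-\rot$ equals $4j+8$. So (\ref{Q}) and the Sobolev embedding give
\[
\cQ_\varphi(h_*)=\frac{|\kappa|^2}{32}\int\la k,(2-\rot)k\ra\gtrsim\|k\|_{H^{1/2}}^2\gtrsim\|k\|_3^2.
\]
Finally, $(\gamma^{-1})^*k-h_*$ lies in $\im\cC$ and is thus orthogonal to $h_*$. The Jacobian of $\gamma$ is at most $\mu^{-3}$ and has integral $\omega_3$. Hence
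\[
\|h_*\|_2^2=\int\la h_*,(\gamma^{-1})^*k\ra\lesssim\int|k|\,\mathrm{Jac}\,\gamma\leq\|k\|_3\,\|\mathrm{Jac}\,\gamma\|_{3/2}\lesssim\mu^{-1}\|k\|_3.
\]
So $\|k\|_3\gtrsim\mu$, as required.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm_open}(a) and (b)]
We show that there is $\varepsilon_0>0$ such that $\lmin^+(g_h)=\Lambda$ whenever
\[
h=t(h_*+e),\qquad0<|t|<\varepsilon_0,\qquad\|e\|_{C^4}<\varepsilon_0.
\]
The metrics conformal to such a $g_h$ form a $C^4$-open set. It contains the metrics named in the theorem; for the Berger metrics take $h_*=\mathrm{diag}(2,-1,-1)$. For $n\geq5$ the field $h_*$ does not depend on the sign of Clifford multiplication, so the conclusion then holds for $\lmin^-$ as well.

Suppose that $\lambda:=\lmin^+(g_h)<\Lambda$ along a sequence with $t\to0$ and $\|e\|_{C^4}\to0$. Replacing $h_*$ by $-h_*$ if necessary, we assume $t>0$. The operator $E:=D_h-D:W^{1,q}\to L^q$ has norm $O(t)$. So $D_h$ is uniformly invertible, and $K:=D_h^{-1}-G:L^q\to L^{q'}$ has norm $O(t)$. Let $\chi$ be the spinor from Theorem \ref{thm_ammann} and put $\psi:=D_h\chi$. Then $(\psi,D_h^{-1}\psi)=\lambda^n$ and $\|\psi\|_q^2=\lambda^{n+1}$. Therefore
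\begin{equation}\label{balance}
\delta(\psi)+\lambda^n\Big(1-\frac\lambda\Lambda\Big)=(\psi,K\psi).
\end{equation}
Both terms on the left are nonnegative, and the right hand side is $O(t\lambda^{n+1})$. Hence $\lambda\to\Lambda$ and $\delta(\psi)\to0$. By Theorem \ref{thm_wz} there are bubbles $\varphi'$ with $\|\psi-U'\|_q\to0$.

We apply Lemma \ref{lem_gauge}(a) at the center $o$ of $\varphi'$ and pull back $\chi$ and $\psi$ by $\Theta$. This pull-back is an isometry of $L^q$, and it changes $U'$ by $o(1)$. Indeed, after dilation by the scale of $\varphi'$, the bubbles $\varphi'$ lie in a compact family and $\Theta$ converges to the identity in $C^1_{loc}(\R^n)$. We write again $h,\chi,\psi,E,K$ for the new objects. Then (\ref{balance}) and $\|\psi-U'\|_q\to0$ still hold. In addition $h$ is now normalized at $o$, and
\begin{equation}\label{newh}
\|h\|_{C^3}\lesssim t,\qquad\|h-th_*-\cC X\|_{C^3}=o(t).
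\end{equation}

By Theorem \ref{thm_wz} there is a bubble $\varphi$ with $\psi=cU+r$ and $\|r\|_q^2\lesssim\delta(\psi)$. We have $c\to1$ and $\|U-U'\|_q\to0$. Let $z$ and $\mu$ be the center and the scale of $\varphi$. Since $|U|^q$ is comparable to $\mu^n(\mu+\mathrm{dist}(\cdot,z))^{-2n}$, the scales of $\varphi$ and $\varphi'$ are comparable and $\mathrm{dist}(z,o)\lesssim\mu$. So Lemma \ref{lem_size} applies. With $\varepsilon:=t\mu^\nu$ it gives $\|E\varphi\|_q\lesssim\varepsilon$ and $|(E\varphi,\varphi)|\lesssim\varepsilon^2$. From
\[
KU=-D_h^{-1}E\varphi,\qquad(U,KU)=-(E\varphi,\varphi)+(E\varphi,D_h^{-1}E\varphi)
\]
we deduce
\[
(\psi,K\psi)\lesssim\varepsilon^2+\varepsilon\|r\|_q+t\|r\|_q^2.
\]
By (\ref{balance}) it follows that $\|r\|_q\lesssim\varepsilon$ and $\Lambda-\lambda\lesssim\varepsilon^2$. Comparing the norms of $\psi$ and $U$ we get $c=1+O(\varepsilon)$. Thus
\[
w:=\chi-\varphi=D_h^{-1}(\psi-U-E\varphi)\qquad\textrm{satisfies}\qquad\|w\|_{W^{1,q}}\lesssim\varepsilon.
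\]

We now expand the equation and the energy at $\varphi$. Since $2<q'\leq3$, the first order Taylor remainder of $|\chi|^{q'-2}\chi$ is pointwise $O(|w|^{q'-1})$. The second order remainder of $|\chi|^{q'}$ is $O(|w|^{q'})$. Together with Lemma \ref{lem_size} and $\|Ew\|_q\lesssim t\varepsilon$, this gives
\[
\|P_\varphi w+D'_h\varphi\|_q=o(\varepsilon),\qquad2I(h,\chi)-2I(0,\varphi)=B_\varphi(h,w)+o(\varepsilon^2).
\]
We have $2I(h,\chi)=\lambda^n/n$ and $2I(0,\varphi)=\Lambda^n/n$. By Lemma \ref{lem_hess}, and then by (\ref{newh}) and (\ref{Qbound}), we conclude that
\[
\frac{\lambda^n-\Lambda^n}n=\cQ_\varphi(h)+o(\varepsilon^2)=t^2\cQ_\varphi(h_*)+o(t^2\mu^{2\nu}).
\]
By Lemma \ref{lem_pos} the right hand side is eventually positive. This contradicts $\lambda<\Lambda$.
\end{pf}

\begin{pf}[Proof of Corollary \ref{cor}]
By (\ref{dual}), $1/\lmin^\pm$ is a supremum of continuous functions on the open set $\Minv(M)$. Hence (\ref{strict}) is an open condition there. For $n\in\{3,4\}$ it holds on a dense subset by Theorem \ref{thm_generic}. For $n=2$ and $n\geq5$, Theorem \ref{thm_open} provides a manifold $M$ and a nonempty open subset of $\Minv(M)$ on which it fails. Finally, $\Minv(M)$ is $C^\infty$-dense in the space of all metrics if $n=3$, or if $n=4$ and $\hat A(M)=0$ (see \cite{maier}, \cite{adh}).
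\end{pf}

\end{document}
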